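\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[The Sobolev threshold for Landau damping]{The sharp Sobolev threshold for Landau damping in the Vlasov--HMF model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Vlasov--HMF model is the basic example of a confined Vlasov equation with nonlinear Landau damping in finite regularity. Faou and Rousset proved this in $H^s$ for $s\geq 7$, while nearby travelling waves are an obstruction only for $s<3/2$. We show that damping holds, uniformly on a small weighted $H^s$ ball, if and only if $s>5/2$. For an interaction with Fourier modes $\pm1,\dots,\pm n$ the condition is $s>n+3/2$. At the threshold there are arbitrarily small smooth perturbations of a stable equilibrium which relax to an unstable equilibrium, and others whose force returns to a fixed size at an arbitrarily late time.
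\end{abstract}

\maketitle

\section{Introduction}

The Vlasov equation on $\T=\R/2\pi\Z$ with $n$ interacting modes is
\begin{equation}\label{e.vlasov}
\partial_tf+v\,\partial_xf+E(t,x)\,\partial_vf=0 \ \hbox{ in } \ [0,\infty)\times\T\times\R \ \hbox{ with } \ f(0)=f_0,
\end{equation}
where the force is determined from the Fourier coefficients $\rho_k(t)$ of the density $\int f\,dv$ by
\begin{equation}\label{e.force}
E(t,x)=\sum_{1\leq|k|\leq n}E_k(t)e^{ikx},\qquad E_k=-ikw_k\rho_k .
\end{equation}
The real numbers $w_k=w_{-k}$ are the coefficients of the interaction potential. The case $n=1$ is the Hamiltonian mean field (HMF) model, which is widely used in physics as a model of long range interaction.

Every function $\mu(v)$ is a steady state. Its linear stability is decided by
\[
D_k[\mu](\lambda)=1+k^2w_k\int_0^\infty t\,\hat\mu(kt)e^{-\lambda t}\,dt,\qquad 1\leq k\leq n .
\]
We call $\mu$ \emph{Penrose stable} if these functions have no zero with $\operatorname{Re}\lambda\geq0$, and \emph{unstable} if one of them has a zero with $\operatorname{Re}\lambda>0$. Throughout, $\mu$ is a fixed nonnegative, Penrose stable Schwartz function. Perturbations are measured in the space $X^s$ with norm
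\[
\|g\|_s=\|g\|_{H^s(\T\times\R)}+\|vg\|_{H^s(\T\times\R)} .
\]
We say that \emph{uniform Landau damping holds in $X^s$} if, for some $\ep>0$,
\begin{equation}\label{e.uniform}
\lim_{t\to\infty}\ \sup\big\{\|E(t)\|_{L^\infty}:\ \|f_0-\mu\|_s\leq\ep\big\}=0 .
\end{equation}
Any decay estimate on the $\ep$-ball, however slow its rate, implies \eqref{e.uniform}. The problem is to determine for which $s$ it holds.

One candidate for the threshold is $3/2$, because $D_k[\mu]$ depends continuously on $\mu\in H^s$, uniformly in $\operatorname{Re}\lambda\geq0$, precisely when $s>3/2$. However, the spatial average of the solution does not stay as regular as the data. Suppose that $f_0$ contains a smooth wave of small amplitude $\beta$ in the spatial modes $\pm1$. A force in mode $k+1$, acting on this wave at a time of order $T$, produces a later force in mode $k$ which is larger by a factor of order $\beta T$. This is the plasma echo. Starting from mode $n$ there are $n-1$ echoes. One further interaction, with the same gain, alters the spatial average at velocity frequency $T$. Thus $n$ derivatives may be lost between the data and the spatial average, which suggests the threshold $n+3/2$.

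We show that this count is exact.

\begin{theorem}\label{t.damping}
Let $s>n+\frac32$. There are $\ep_0,C>0$ such that, if $\|f_0-\mu\|_s\leq\ep_0$, then
\[
|\rho_k(t)|\leq C\|f_0-\mu\|_s\,(1+t)^{-(s-n+k)} \ \hbox{ for all } \ t\geq0,\ 1\leq k\leq n .
\]
Moreover $f(t,x+tv,v)$ converges in $L^2$ as $t\to\infty$, and the spatial average of the limit is Penrose stable.
\end{theorem}

For the HMF model the rate is $t^{-s}$, the same as for free transport.

\begin{theorem}\label{t.failure}
Suppose that $w_1,\dots,w_n$ are all nonzero, and let $s=n+\frac32$ and $\ep>0$.
\begin{enumerate}
\item[(i)] There is a smooth $f_0>0$ with $\|f_0-\mu\|_s<\ep$ such that, after a finite time, $E$ vanishes identically and the spatial average of $f$ is an unstable equilibrium.
\item[(ii)] There is $\delta>0$ with the following property. For every sufficiently large $t$ there is a smooth $f_0>0$ with $\|f_0-\mu\|_s<\ep$ and $\|E(t)\|_{L^\infty}\geq\delta$.
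\end{enumerate}
\end{theorem}

\begin{corollary}
If $w_1,\dots,w_n$ are all nonzero and $s\geq0$, then uniform Landau damping holds in $X^s$ if and only if $s>n+\frac32$. For the HMF model it holds if and only if $s>\frac52$.
\end{corollary}

The datum in Theorem \ref{t.failure}(ii) depends on $t$. We do not decide whether, for $\frac32<s\leq n+\frac32$, a single small datum can have a force which does not tend to zero.

\subsection{Literature}
Nonlinear Landau damping on the torus was proved by Mouhot and Villani \cite{MV} for analytic and some Gevrey data, after damped solutions had been constructed from final data by Caglioti and Maffei \cite{CM}. For the Poisson interaction the regularity was lowered by Bedrossian, Masmoudi and Mouhot \cite{BMM}, and to Gevrey-3 by Ionescu, Pausader, Wang and Widmayer \cite{IPWW}. Bedrossian \cite{B} constructed arbitrarily long echo chains, showing that these theorems do not extend in general to Sobolev spaces. Recently Luo \cite{L} constructed a solution with infinitely many echo cascades. These examples use infinitely many interacting modes.

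The closest work to ours is that of Faou and Rousset \cite{FR}. They proved damping for the HMF model for $s\geq7$, with rate $t^{-(s-1)}$, and they indicated an extension to $n$ modes for $s\geq\max(4n+2,2n+5)$. They allow equilibria of finite regularity and somewhat weaker velocity weights than we do. See \cite{BCR} for the scattering problem in this model and \cite{FRS} for inhomogeneous equilibria. In the opposite direction Lin and Zeng \cite{LZ} found travelling waves and unstable equilibria in every $H^s$ neighborhood of a homogeneous state when $s<3/2$. For $s>3/2$ they showed that there are no nontrivial invariant structures near a stable state, and they suggested that $3/2$ might be critical for damping as well. Their paper treats the Poisson interaction, and it is noted in \cite{FR} that the arguments extend to the HMF model. Our results close the gap between $3/2$ and $7$, and show that the threshold for \eqref{e.uniform} is one full derivative above the threshold for travelling waves.

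Several ingredients of the proofs have earlier sources. The Volterra equation for the density and Fourier weights which weaken in time are used in \cite{MV,BMM}. An expansion in iterated echoes appears in Grenier, Nguyen and Rodnianski \cite{GNR}. The configuration of a low frequency wave and a high frequency seed is that of \cite{B}, and for inhomogeneous solutions with zero force see Zillinger \cite{Z}. Choosing the force first and solving for the distribution afterwards is the method of Bernstein, Greene and Kruskal \cite{BGK} for steady states; here it is applied to a time dependent force. The bootstrap in Section \ref{s.revival} is of the type used by Guo and Strauss \cite{GS}.

\section{Notation}

We write $\jb{t}=(1+t^2)^{1/2}$, $|E(t)|=\sum_k|E_k(t)|$ and
\[
\hat g(k,\eta)=\frac1{2\pi}\int_{\T\times\R}g(x,v)e^{-ikx-i\eta v}\,dxdv,\qquad \xi=(k,\eta).
\]
For a function of $v$ alone, $\hat\mu(\eta)=\hat\mu(0,\eta)$. Distribution functions and forces are real, so negative modes are determined by positive ones. We put $X^\infty=\bigcap_sX^s$. Note that $\sup|\hat g|\lesssim\|g\|_{L^1}\lesssim\|g\|_0$. Constants in $\lesssim$ depend on $n$, $s$, $\mu$ and the $w_k$, and further dependence is announced where it occurs.

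The force is a trigonometric polynomial whose coefficients are controlled by $\|f_0\|_{L^1}$. The method of characteristics therefore gives a unique solution for all positive and negative times, see \cite{D,FR}. It preserves the $L^1$ norm, positivity, and membership in each $X^s$.

We use the Paley--Wiener theorem \cite[Chapter 2, Theorem 4.1]{GLS}: if $K\in L^1(0,\infty)$ and $1+\int_0^\infty K(t)e^{-\lambda t}dt\neq0$ for $\operatorname{Re}\lambda\geq0$, then there is $G\in L^1(0,\infty)$ with $G+K*G=K$. Consequently
\begin{equation}\label{e.pw}
\rho+K*\rho=S \ \hbox{ implies } \ \rho=S-G*S .
\end{equation}
If $t^MK\in L^1$ for all $M$ then the same is true of $G$. This follows by induction after multiplying $G+K*G=K$ by $t^M$.

\section{General strategy}

Both theorems come from one expansion of the density. The profile $F(t,z,v)=f(t,z+tv,v)$ solves
\begin{equation}\label{e.profile}
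\partial_tF+L_tF=0,\qquad L_t=E(t,z+tv)(\partial_v-t\partial_z),
\end{equation}
and $\rho_k(t)=\hat F(t,k,kt)$. For a given force this equation is linear. Its Fourier transform is
\begin{equation}\label{e.fourier}
\partial_t\hat F(t,k,\eta)=-i(\eta-kt)\sum_lE_l(t)\hat F(t,k-l,\eta-lt).
\end{equation}

A \emph{word} of length $m\geq0$ is a sequence $\ell=(l_1,\dots,l_m)$ with $1\leq|l_i|\leq n$. Its weight is $|\ell|=\sum|l_i|$. Given $0\leq t_0\leq t$ define
\begin{equation}\label{e.term}
I_\ell(t,k,\eta)=(-i)^m\int_{t>\tau_1>\dots>\tau_m>t_0}\ \prod_{i=1}^m\theta_iE_{l_i}(\tau_i)\ \hat F(t_0,j,\zeta)\,d\tau,
\end{equation}
where $j=k-\sum l_i$, $\zeta=\eta-\sum l_i\tau_i$ and
\begin{equation}\label{e.theta}
\theta_i=\eta-k\tau_i-\sum_{p<i}l_p(\tau_p-\tau_i)=\zeta-j\tau_i+\sum_{p>i}l_p(\tau_p-\tau_i).
\end{equation}
Iterating \eqref{e.fourier} shows that $\hat F(t,k,\eta)$ is the sum of the $I_\ell$ over words of length less than $M$, plus a remainder. The remainder is the sum of \eqref{e.term} over words of length $M$, with $\hat F(\tau_M)$ in place of $\hat F(t_0)$.

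For the density we take $\eta=kt$ with $1\leq k\leq n$. In the variables $u_i=t-\tau_i$ we then have
\begin{equation}\label{e.u}
\theta_i=ku_i-\sum_{p<i}l_p(u_i-u_p),\qquad |\theta_i|\leq nm|u_i|,\qquad \zeta=jt+\sum l_iu_i .
\end{equation}
The following observation limits the loss to one derivative per mode.

\begin{lemma}\label{l.dichotomy}
Let $\eta=kt$ with $1\leq k\leq n$. At any point of the domain of integration where $|\zeta|<t$, one of the following holds:
\begin{enumerate}
\item[(a)] $|\ell|\geq k+1$;
\item[(b)] all $l_i$ are positive, $|\ell|=k$, $j=0$ and $\theta_m=\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $0\leq\tau_i\leq t$ we have $\zeta\geq(k-\sum_{l_i>0}l_i)t$. So the positive letters sum to at least $k$. If (a) fails they sum to exactly $k$ and there are no others. Then $j=0$, and $\theta_m=\zeta$ by \eqref{e.theta}.
\end{proof}

For Theorem \ref{t.damping} we expand from a time $t_0$ comparable to $t$. Set
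\[
K_k(t)=k^2w_kt\,\hat\mu(kt),\qquad S_k=\rho_k+K_k*\rho_k,\qquad s_k=s-n+k,
\]
and
\[
\|\rho\|_{(a)}=\sup_{[0,1]}|\rho|+\sup_{T\geq1}T^a\|\rho\|_{L^2\cap L^\infty(T,2T)} .
\]
The main step is the next estimate.

\begin{proposition}\label{p.source}
Let $s>n+\frac32$, $\ep=\|f_0-\mu\|_s\leq1$ and $t_*>0$. Suppose that $N:=\max_k\|\rho_k{\bf 1}_{[0,t_*]}\|_{(s_k)}\leq1$. Then for all $T$ larger than a constant, and $1\leq k\leq n$,
\[
T^{s_k}\|S_k{\bf 1}_{[0,t_*]}\|_{L^2\cap L^\infty(T,2T)}\lesssim\ep+N/T+N^2 .
\]
\end{proposition}

For Theorem \ref{t.failure} we choose the force first. Its first mode is selected to make the spatial average unstable. Its mode $k+1$ is selected so that the echo supplies the density required in mode $k$. The density still missing is then supplied by a small change of the data, found by solving a linear equation.

\subsection{Regularity}
We need an energy estimate for
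\begin{equation}\label{e.inhom}
\partial_th+L_th=b .
\end{equation}
Let $A(t,\xi)>0$ be a weight of polynomial growth which is nonincreasing in $t$, and put $\|h\|_A^2=\|A\hat h\|_{L^2}^2+\|A\partial_\eta\hat h\|_{L^2}^2$. Let $Q\geq1$ be the ratio of the larger to the smaller of $A(t,\xi)$ and $A(t,\xi')$, where $\xi'=\xi+(l,lt)$. Suppose that
\begin{equation}\label{e.Q}
Q+|\eta-kt|(Q-Q^{-1})\leq\Gamma(t) \ \hbox{ for all } \xi \hbox{ and } |l|\leq n .
\end{equation}
Then
\begin{equation}\label{e.energy}
\frac d{dt}\|h\|_A\leq C\,\Gamma(t)|E(t)|\,\|h\|_A+\|b\|_A .
\end{equation}
Indeed $L_t$ is skew-adjoint, and the commutator $[A^2,L_t]$ couples $\xi$ to $\xi'$ with a coefficient of modulus $|E_l|\,|\eta-kt|(Q-Q^{-1})A(t,\xi)A(t,\xi')$. The function $vh$ solves \eqref{e.inhom} with source $vb+E(t,z+tv)h$, and multiplication by $E(t,z+tv)$ has weighted norm at most $\Gamma|E|$. This proves \eqref{e.energy} for smooth $h$, and its integrated form follows in general by density. If $A$ is independent of $t$, the estimate also holds backward in time.

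To check \eqref{e.Q} we use that $\eta-kt$ has the same value at $\xi$ and $\xi'$. Hence
\begin{equation}\label{e.symbol}
|\eta-kt|\leq\jb{t}\,\varrho,\qquad \varrho:=\min(|\xi|,|\xi'|).
\end{equation}

The next lemma says that no regularity is lost at frequencies well above $t$.

\begin{lemma}\label{l.regularity}
Let $r\geq1$ and $\kappa>0$, and write $\tilde t=t+3$. There is $C_0\geq1$ such that the weight
\[
A(t,\xi)=(1+|\xi|)\min\big\{(1+|\xi|)^{r-1},\ \exp(\kappa|\xi|\,\tilde t^{-1}\log\tilde t)\big\}
\]
equals $(1+|\xi|)^r$ for $|\xi|\geq C_0\tilde t$. It is nonincreasing in $t$, and it satisfies \eqref{e.Q} with $\Gamma=C\tilde t^{\,2+n\kappa}$. The constants depend only on $n$, $r$ and $\kappa$.
\end{lemma}

\begin{proof}
For large $C_0$ we have $\kappa C_0\log\tilde t\geq(r-1)\log(1+C_0\tilde t)$ for all $\tilde t\geq3$. With the concavity of the logarithm this gives the first claim. The second holds because $\tilde t^{-1}\log\tilde t$ decreases.

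The logarithm of the minimum is an increasing concave function of $|\xi|$ with slope at most $\kappa\tilde t^{-1}\log\tilde t$. Since $|\xi'-\xi|\leq n\tilde t$,
\[
Q\leq\frac{1+\varrho+n\tilde t}{1+\varrho}\,\tilde t^{\,n\kappa}.
\]
Together with \eqref{e.symbol} this gives \eqref{e.Q} when $\varrho\leq C_0\tilde t$. When $\varrho\geq C_0\tilde t$ the weight is a pure power, so $Q-Q^{-1}\lesssim\tilde t/\varrho$ and \eqref{e.symbol} applies again.
\end{proof}

\section{Controlling the echoes}

In this section $\sigma=s-n-\frac32>0$, so that $s_k=k+\frac32+\sigma$. We assume the hypotheses of Proposition \ref{p.source} and restrict all times to $[0,t_*]$. Summing over dyadic intervals gives, for $T\geq1$,
\begin{equation}\label{e.Ebounds}
\|E_l\|_{L^2\cap L^\infty(T,\infty)}\lesssim NT^{-|l|-\frac32-\sigma},\qquad
\|E_l\|_{L^1(T,\infty)}\lesssim NT^{-|l|-1-\sigma}.
\end{equation}
In particular $\int\jb{t}^{2+\sigma/2}|E|\,dt\lesssim N$.

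We need three bounds on $g=F-\mu$. The first handles case (a) of Lemma \ref{l.dichotomy}, the second handles large $\zeta$, and the third handles case (b).

\begin{lemma}\label{l.g}
There is $C_0\geq1$ such that, for all $t\leq t_*$, all $j$ and all $T\geq C_0(t+3)$,
\begin{align}
\|g(t)\|_1+\|\hat g(t,j,\cdot)\|_{L^1}&\lesssim\ep+N,\label{e.low}\\
\|\hat g(t,j,\cdot)\|_{L^2\cap L^\infty(|\eta|\geq T)}&\lesssim(\ep+N/T)\,T^{-s},\label{e.high}\\
\|\eta\,\hat g(t,0,\eta)\|_{L^1}&\lesssim\ep+N.\label{e.zero}
\end{align}
\end{lemma}

We deduce the proposition before proving the lemma.

\begin{proof}[Proof of Proposition \ref{p.source}]
Let $T\geq6C_0$, $t\in(T,2T)$ and $p\in\{2,\infty\}$. Expand $\rho_k(t)$ from $t_0=T/(2C_0)$, with a fixed $M\geq s+1$. Then \eqref{e.high} applies at time $t_0$. By \eqref{e.u} every $\theta_i$ is $O(T)$. Put $e_l=T|E_l|{\bf 1}_{(t_0,t_*)}$, so that by \eqref{e.Ebounds}
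\begin{equation}\label{e.el}
\|e_l\|_{L^1}\lesssim NT^{-|l|-\sigma},\qquad \|e_l\|_{L^p}\lesssim NT^{-|l|-\frac12-\sigma}.
\end{equation}
Each $|I_\ell|$ is bounded by a constant times the convolution of $|\hat F(t_0,j,\cdot)|$ with dilates of $e_{l_1},\dots,e_{l_m}$, evaluated at $kt$. We estimate it in $L^p(T,2T)$ by Young's inequality.

The remainder is pointwise $O(N^MT^{-M})$ because $\hat F$ is bounded, so its norm is $O(N^2T^{-s})$. The empty word gives $\hat g(t_0,k,kt)$, which is covered by \eqref{e.high} since $s_k\leq s$.

In the other terms write $F=\mu+g$. The only term of length one containing $\mu$ has $l_1=k$, and it equals $-\int_{t_0}^tK_k(t-\tau)\rho_k(\tau)\,d\tau$. Since $t_0\leq T/2$ and $K_k$ decays rapidly, it cancels $K_k*\rho_k$ up to an error with norm $O(NT^{-s-1})$.

Each remaining term contains $g$ or has length at least two. On the region $|\zeta|\geq T$ we put $\hat\mu$ or $\hat g$ in $L^p$ and all the $e_{l_i}$ in $L^1$. By \eqref{e.high} and the decay of $\hat\mu$ the result is $O(N(\ep+1/T)T^{-s})$.

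On the region $|\zeta|<T$ we use Lemma \ref{l.dichotomy}, placing $e_{l_1}$ in $L^p$ and everything else in $L^1$. In case (a), \eqref{e.low} and \eqref{e.el} give the bound
\[
CN(\ep+N)T^{-|\ell|-\frac12-\sigma}\leq CN(\ep+N)T^{-s_k}.
\]
In case (b) we have $j=0$, and we keep $\theta_m=\zeta$ instead of bounding it by $T$. Then \eqref{e.zero} gives
\[
CN(\ep+N)T^{-1}T^{-k-\frac12-\sigma}=CN(\ep+N)T^{-s_k}.
\]
There are finitely many terms, so the proof is complete.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.g}]
Write $g=g'+g''$. Here $g'$ solves \eqref{e.profile} with data $f_0-\mu$, and $g''$ solves \eqref{e.inhom} with zero data and source $-E(t,z+tv)\mu'(v)$. Let $A'$ and $A''$ be the weights of Lemma \ref{l.regularity} with $n\kappa=\sigma/2$ and with $r=s$ and $r=s+1$ respectively. Since $\int\Gamma|E|\,dt\lesssim N$, \eqref{e.energy} gives
\[
\|g'(t)\|_{A'}\lesssim\ep,\qquad \|g''(t)\|_{A''}\lesssim N .
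\]
Both weights are at least $1+|\xi|$, which gives \eqref{e.low} by the Cauchy--Schwarz inequality. They are pure powers for $|\xi|\geq C_0(t+3)$, which gives \eqref{e.high}. The $L^\infty$ part follows from the Sobolev inequality in $\eta$.

Since $s>\frac52$, \eqref{e.low} and a dyadic sum of \eqref{e.high} yield
\[
\|\jb{\eta}^2\hat g(t,j,\eta)\|_{L^1}\lesssim(\ep+N)\jb{t}^2 .
\]
By \eqref{e.fourier} with $k=0$ it follows that $\|\eta\,\partial_t\hat g(t,0,\eta)\|_{L^1}\lesssim(\ep+N)\jb{t}^2|E(t)|$. Integration in time proves \eqref{e.zero}.
\end{proof}

\subsection{Closing the estimates}

\begin{proof}[Proof of Theorem \ref{t.damping}]
We have $\frac d{dt}\|g\|_{L^1}\lesssim|E|\lesssim\|g\|_{L^1}$. So $|\rho_k|+|S_k|\leq C(T_0)\ep$ on $[0,2T_0]$, for any fixed $T_0$. Using Proposition \ref{p.source} for $T\geq T_0$, as long as $N\leq1$,
\[
\|S_k{\bf 1}_{[0,t_*]}\|_{(s_k)}\leq C(T_0)\ep+CN/T_0+CN^2 .
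\]
Translation by $u\geq0$ has norm $O(\jb{u}^a)$ for $\|\cdot\|_{(a)}$. Hence, by \eqref{e.pw} and Penrose stability, $N$ obeys the same bound with larger constants. Fix $T_0$ so large that the middle term can be absorbed. Then $N\leq C\ep+CN^2$. Since $N$ is continuous in $t_*$ and is $O(\ep)$ for small $t_*$, we get $N\lesssim\ep$ for all $t_*$ when $\ep$ is small. This is the decay estimate.

By \eqref{e.low}, $\|\partial_tF\|_{L^2}\lesssim\jb{t}|E(t)|$, which is integrable. So $F(t)$ converges in $L^2$. Let $\mu_\infty$ be the spatial average of the limit. By \eqref{e.zero} and Fatou's lemma, $|D_k[\mu_\infty]-D_k[\mu]|\lesssim\ep$ on $\operatorname{Re}\lambda\geq0$. On that half plane $D_k[\mu]$ is bounded away from zero, since it has no zeros and tends to $1$ at infinity. Thus $\mu_\infty$ is Penrose stable.
\end{proof}

\section{Prescribing the force}\label{s.prescribe}

This section proves Theorem \ref{t.failure}(i). From now on $s=n+\frac32$ and all of $w_1,\dots,w_n$ are nonzero. We may assume that $\ep$ is small.

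We first replace $\mu$ by a background $f^0$ which has compactly supported Fourier transform and contains a small wave. Let $\mu_*$ be the convolution of $\mu$ with a nonnegative band limited Schwartz approximation of the identity, plus a small positive multiple of
\[
\frac{\sin^2v}{v^2}+\frac{\cos^2v}{(v-\pi/2)^2}\ \gtrsim\ \jb{v}^{-2}.
\]
Fix $\psi\in C_c^\infty(0,1)$ with $\psi\geq0$ and $\int\psi=1$. Define $f^0$ by
\[
\hat f^0(0,\eta)=\hat\mu_*(\eta),\qquad \hat f^0(-1,\eta)=\beta\psi(\eta),\qquad \hat f^0(1,\eta)=\beta\psi(-\eta),
\]
with all other modes zero. Choosing $\mu_*$ close to $\mu$ and then $\beta>0$ small, we have $f^0\in X^\infty$ and, for some $c>0$,
\begin{equation}\label{e.background}
\|f^0-\mu\|_s<\ep/2,\qquad f^0\geq c\jb{v}^{-2},\qquad D_*:=D_1[\mu_*](0)\neq0 .
\end{equation}
The last property follows from Penrose stability, because $s>\frac32$ and $\ep$ is small. The wave creates no force by itself, since $\hat f^0(k,kt)=0$ for $k\geq1$ and $t\geq0$.

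There are two further parameters, $J\geq1$ and a time $T$ which is large depending on $J$. The first mode of the force is
\begin{equation}\label{e.E1}
E_1(t)=\frac{\gamma}{Jt^3}\,\psi\Big(\frac{\log(t/T)}J\Big),\quad\hbox{ where }\quad
i\beta w_1\gamma\int\psi(y)\exp\big(-e^{J(y-1)}\big)\,dy=D_* .
\end{equation}
The integral lies in $[e^{-1},1]$, so $\gamma$ is bounded independently of $J$. Spreading $E_1$ over many dyadic scales is what allows us to reach the endpoint value of $s$.

For the rest of this section constants may depend on $f^0$. Those written $C$ or $\lesssim$ are independent of $J$ and $T$. Those written $C_J$ or $O_J$ may depend on $J$ but not on $T$.

\subsection{An approximate solution}
Let $\cS^a$ be the class of families of functions $T^{-a}b_T(t/T)$, where the $b_T$ are supported in a fixed compact subset of $(0,\infty)$ and each of their derivatives is bounded uniformly in $T$. The compact set and the bounds may depend on $J$. We call $e\in\cS^a$ \emph{tame} in $\cS^a$ if
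\begin{equation}\label{e.tame}
|e(t)|\leq\frac{C}{Jt^a}\,{\bf 1}_{[T/C,\,Ce^JT]}(t)+C_JT^{-a-1}.
\end{equation}
Every element of $\cS^{a+1}$ is tame in $\cS^a$, and $E_1$ is tame in $\cS^3$.

We use forces with $E_l\in\cS^{|l|+2}$ and $E_{-l}=\overline{E_l}$, extended by zero to negative times. Let $F$ solve the linear equation \eqref{e.profile} with $F(0)=f^0$, and expand it from $t_0=0$. Only $|j|\leq1$ and $|\zeta|\leq C$ contribute to \eqref{e.term}.

\begin{lemma}\label{l.terms}
Let $1\leq k\leq n$ and $I(t)=I_\ell(t,k,kt)$, where $\ell$ is a fixed nonempty word. Regard the $m$ factors $E_{l_i}$ in \eqref{e.term} as independent functions.
\begin{enumerate}
\item[(i)] If the $i$-th factor is in $\cS^{|l_i|+2+a_i}$ with $a_i\geq0$, then $I\in\cS^{\max(|\ell|,k+1)+1+\sum a_i}$.
\item[(ii)] If the $i$-th factor is tame in $\cS^{|l_i|+2}$ for every $i$, then $I$ is tame in $\cS^{k+2}$.
\end{enumerate}
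\end{lemma}

\begin{proof}
(i) On the support of the integrand $\tau_1<t$ and $kt=\zeta+\sum l_i\tau_i$. So $t$ is comparable to $T$, and $\theta_i=O_J(T)$. Given $\tau_1,\dots,\tau_{m-1}$, the condition $|\zeta|\leq C$ confines $\tau_m$ to an interval of bounded length. Hence
\begin{equation}\label{e.size}
|I|\leq C_JT^{2m-1}\prod_iT^{-|l_i|-2-a_i}=C_JT^{-|\ell|-1-\sum a_i}.
\end{equation}
If $|\ell|\leq k$ then either $I=0$ or case (b) of Lemma \ref{l.dichotomy} holds. In that case $|\ell|=k$ and $\theta_m$ is bounded, which gains a factor $T^{-1}$.

It remains to bound derivatives. If $j=0$ use the variables $u_i$. By \eqref{e.u}, $\partial_t$ then falls only on the force factors, and each derivative gains $T^{-1}$. If $j=\pm1$ substitute $\tau_i=t\tau_i'$. Then $t\partial_tI$ is the sum of $2mI$ and of integrals of the same form, in which one force factor $e(\tau)$ is replaced by $\tau e'(\tau)$, or $\psi(\zeta)$ by $\zeta\psi'(\zeta)$. These obey the same bound, and the argument can be repeated.

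(ii) If $|\ell|\geq k+2$ then $I\in\cS^{k+3}$ by (i). The size estimate in (i) also shows that the last term of \eqref{e.tame} contributes $O_J(T^{-k-3})$. So we may assume that $|\ell|\leq k+1$ and bound each factor by the first term of \eqref{e.tame}. The integral then vanishes unless $T/C\leq t\leq Ce^JT$, and we must bound it by $CJ^{-1}t^{-k-2}$.

If $|\ell|=k$ then $\zeta=\sum l_iu_i$ with all $l_i>0$. All $u_i$ and $\theta_i$ are bounded, and $|I|\lesssim J^{-1}t^{-k-2m}$.

Let $|\ell|=k+1$. If some $l_i<0$ then $\zeta\geq\tau_i\geq T/C$, and the integrand vanishes. So all letters are positive, $j=-1$, and
\[
\sum l_iu_i=t+\zeta .
\]
Where $\tau_m\geq t/3$ all the $\tau_i$ are comparable to $t$, and the computation in \eqref{e.size} gives $CJ^{-1}t^{-k-2}$.

Where $\tau_m<t/3$ we have $u_m>2t/3$. This forces $l_m=1$, hence $m\geq2$ and $\sum_{i<m}l_iu_i=\tau_m+\zeta$. Thus $u_i\lesssim\tau_m$ and $\tau_i\geq t/2$ for $i<m$. By \eqref{e.u} and $\theta_m=\zeta+\tau_m$, every $\theta_i$ is $O(\tau_m)$. Given $\tau_m$, the other variables range over a set of measure $O(\tau_m^{m-2})$. This region therefore contributes at most
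\[
\frac{C}{Jt^{2(m-1)+k}}\int_{T/C}^{\min(t,\,Ce^JT)}\tau^{2m-2}\,\frac{d\tau}{J\tau^3}
\leq\frac{C}{Jt^{k+2}}\int_{T/C}^{Ce^JT}\frac{d\tau}{J\tau}\lesssim\frac1{Jt^{k+2}}.\qedhere
\]
\end{proof}

The defect in the self-consistency condition \eqref{e.force} is
\[
R_k(t)=\hat F(t,k,kt)-\frac{iE_k(t)}{kw_k},\qquad t\geq0,\quad 1\leq k\leq n .
\]
It vanishes near $t=0$, and we extend it by zero to $t<0$. Let $P_k$ be the same expression with $\hat F$ replaced by the sum of the $I_\ell$ over words of length at most $n+2$.

\begin{lemma}\label{l.chain}
There are $E_2,\dots,E_n$, with $E_l$ tame in $\cS^{l+2}$, such that $P_k\in\cS^{n+3}$ for $k<n$ and $P_n$ is tame in $\cS^{n+2}$.
\end{lemma}

\begin{proof}
By Lemma \ref{l.terms}, each $P_k$ is tame in $\cS^{k+2}$ whenever all the $E_l$ are tame. For $n=1$ there is nothing more to prove. Otherwise start from $E_2=\dots=E_n=0$. We make passes $a=0,\dots,n-1$, each with steps $q=1,\dots,n-1$. Before step $q$ of pass $a$ we require
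\begin{equation}\label{e.induction}
P_k\in\cS^{k+3+a} \ \hbox{ for } k<q,\qquad P_k\in\cS^{k+2+a} \ \hbox{ for } q\leq k<n .
\end{equation}
This holds at the start.

The step adds to $E_{q+1}$ the function $e\in\cS^{q+3+a}$ defined by
\[
e\Big(\frac{qt}{q+1}\Big)=\frac{(q+1)^2}{i\beta q\,t}\,P_q(t),
\]
and adds $\bar e$ to $E_{-q-1}$. The function $e$ is tame in $\cS^{q+3}$ because $P_q$ is tame in $\cS^{q+2}$. Through the word $(q+1)$ it changes $P_q$ by
\[
-\frac{i\beta q}{(q+1)^2}\int(t+\zeta)\,e\Big(\frac{qt-\zeta}{q+1}\Big)\psi(\zeta)\,d\zeta\ \in\ -P_q+\cS^{q+3+a}.
\]
The word $(-q-1)$ does not contribute to $P_q$, since it has $j>1$. Every other word containing a letter $\pm(q+1)$ has weight at least $q+2$. By Lemma \ref{l.terms}(i) such words change $P_q$ by an element of $\cS^{q+3+a}$.

By the same lemma, $P_k$ changes by an element of $\cS^{q+2+a}\subset\cS^{k+3+a}$ if $k<q$, and by an element of $\cS^{k+2+a}$ if $k>q$. For $k=q+1$ this includes the explicit term $-ie/(kw_k)$. So \eqref{e.induction} holds for the next step. After the last pass $P_k\in\cS^{k+n+2}\subset\cS^{n+3}$ for all $k<n$.
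\end{proof}

Fix this force, and fix $T_1=C_JT$ such that it vanishes for $t\geq T_1$. We have
\begin{equation}\label{e.small}
\int\big(|E|+|\partial_tE|+|\partial_t^2E|\big)\,dt\leq C_JT^{-2}.
\end{equation}

Next we bound the long words. The second formula in \eqref{e.theta} gives $|\theta_i|\leq C_JmT$, and the ordering of the times gives a factor $1/m!$. With \eqref{e.small} this yields, for $m\geq1$,
\begin{equation}\label{e.long}
\sum_{\ell\text{ of length }m}|I_\ell(t,k,\eta)|\leq(C_J/T)^m\,{\bf 1}_{\{|\eta|\leq C_JmT\}} .
\end{equation}
For fixed $(k,\eta)$, the first formula in \eqref{e.theta} shows in the same way that the remainder tends to zero as $M\to\infty$. So the full series converges to $\hat F$.

When $\eta=kt$, the bound \eqref{e.long} also holds for the first two $t$ derivatives. Indeed, in the variables $u_i$ these fall only on the force or on $\psi$, and they produce at most $(m+1)^2$ terms. Summing over $m\geq n+3$ and using Lemma \ref{l.chain}, we get for every $M$
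\begin{equation}\label{e.R}
\big|\partial_t^p\big(R_k-\delta_{kn}P_n\big)(t)\big|\leq C_{J,M}\,T^{-n-3}\jb{t/T}^{-M},\qquad p=0,1,2 .
\end{equation}

\subsection{An exact solution}
We remove the defect by adding a second solution of the same linear equation. Given $y=(y_1,\dots,y_n):\R\to\mathbb C^n$, define a real function $h$ with modes $1\leq|k|\leq n$ by $\hat h(k,kt)=y_k(t)$. Let $H$ solve \eqref{e.profile} with $H(T_1)=h$. Fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ for $t\leq-1$ and $\chi=1$ for $t\geq0$, and set
\[
(\mathcal Qy)_k(t)=\chi(t)\big(\hat H(t,k,kt)-y_k(t)\big).
\]
This function is supported in $[-1,T_1]$.

Expand $H$ backward from $T_1$. This expresses $\mathcal Qy$ as $\chi$ times the series of terms \eqref{e.term} with $m\geq1$, where the domain is now $t<\tau_1<\dots<\tau_m$, the prefactor is $i^m$, and $\hat h$ replaces $\hat F(t_0)$. The formulas \eqref{e.u} still hold, so $|\theta_i|\leq C_JmT$ for $t\geq-1$. In the variables $u_i$, a $t$ derivative falls on the force or on $\hat h(j,jt+\sum l_iu_i)$, where $|j|\leq n$. As in \eqref{e.long}, the series defines a real-linear operator on $C_b^2(\R;\mathbb C^n)$ of norm $O_J(1/T)$.

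For large $T$ there is therefore a solution of
\[
y+\mathcal Qy=-R
\]
with $\|y\|_{C^2}=O_J(T^{-n-2})$. Since $\mathcal Qy$ is supported in $[-1,T_1]$, \eqref{e.R} gives
\begin{equation}\label{e.y}
\big|\partial_t^p\big(y_k+\delta_{kn}P_n\big)(t)\big|\leq C_{J,M}\,T^{-n-3}\jb{t/T}^{-M},\qquad p=0,1,2 .
\end{equation}
In particular $h\in X^\infty$, so the series does represent $H$. For $t\geq0$ we now have
\[
(\hat F+\hat H)(t,k,kt)=\frac{iE_k(t)}{kw_k},\qquad 1\leq k\leq n,
\]
which is \eqref{e.force}. Hence $F+H$ is the profile of the solution of the nonlinear equation with datum
\[
f_0=f^0+H(0).
\]

We check that this datum is close to $\mu$. Recall that $2s=2n+3$, that $P_n$ is tame, and that $P_n'\in\cS^{n+3}$. By \eqref{e.y},
\begin{align*}
\|h\|_s^2&\lesssim\int\jb{t}^{2s}\big(|y|^2+|y'|^2\big)\,dt\\
&\leq\frac C{J^2}\int_{T/C}^{Ce^JT}\frac{dt}t+\frac{C_J}{T^2}\leq\frac CJ+\frac{C_J}{T^2}.
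\end{align*}
The difference $H-h$ solves \eqref{e.inhom} with source $-L_th$ and vanishes at $T_1$. Take $A=(T+|\xi|)^s$. By \eqref{e.symbol}, condition \eqref{e.Q} holds on $[0,T_1]$ with $\Gamma=C_JT^2$, so $\int\Gamma|E|\,dt\leq C_J$. Since $h$ has only the modes $|k|\leq n$, \eqref{e.y} gives
\[
\|L_th\|_A\leq C_J|E(t)|\,T^{s+1}\,T^{-n-\frac32}=C_JT|E(t)| .
\]
By \eqref{e.energy} backward in time and \eqref{e.small}, $\|H(0)-h\|_s\leq C_J/T$. Choosing first $J$ and then $T$ large gives $\|f_0-\mu\|_s<\ep$.

For positivity, \eqref{e.y} and two integrations by parts give $|h|\leq C_JT^{-n-1}\jb{v}^{-2}$. The characteristics change $v$ by at most $\int|E|\,dt\leq1$, so $H(0)$ obeys the same bound. By \eqref{e.background}, $f_0\geq\frac c2\jb{v}^{-2}$ for large $T$.

\subsection{The final equilibrium}
For $t\geq T_1$ the force vanishes and the profile is constant. Since $h$ has no zero mode, the spatial average $\mu_\infty$ is given by $\hat\mu_\infty(\eta)=\hat F(T_1,0,\eta)$. We expand this for $\eta>0$.

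The empty word gives $\hat\mu_*(\eta)$. The only word of length one which contributes is $(1)$, and it gives
\[
-i\beta\eta\int E_1(\tau)\psi(\eta-\tau)\,d\tau=-i\beta\eta E_1(\eta)+O_J(T^{-3}).
\]
Words of length two give $O_J(T^{-3})$, by the computation in \eqref{e.size}. These errors are supported in $\eta\leq C_JT$. Longer words are bounded by \eqref{e.long}. Therefore
\[
\int_0^\infty\eta\,\big|\hat\mu_\infty(\eta)-\hat\mu_*(\eta)+i\beta\eta E_1(\eta)\big|\,d\eta\leq C_J/T .
\]
It follows from \eqref{e.E1} that, as $T\to\infty$ with $J$ fixed,
\[
D_1[\mu_\infty](\Lambda/T)\to D_*-i\beta w_1\gamma\int\psi(y)\exp\big(-\Lambda e^{Jy}\big)\,dy
\]
locally uniformly in $\operatorname{Re}\Lambda>0$. The limit vanishes at $\Lambda=e^{-J}$ by the choice of $\gamma$, and it tends to $D_*\neq0$ as $\Lambda\to+\infty$. By Hurwitz's theorem, $D_1[\mu_\infty]$ has a zero with positive real part when $T$ is large. This proves Theorem \ref{t.failure}(i).

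\section{Instability and revival of the force}\label{s.revival}

We now prove Theorem \ref{t.failure}(ii). The idea is to add a wave which creates no force until a late time $t_1$. The instability then amplifies it within a time of order $\log t_1$, which is too short for an echo to interfere.

Fix the solution of Section \ref{s.prescribe}, and let all constants depend on it. Its profile for $t\geq T_1$ is a function $F_\infty\in X^\infty$ with
\[
F_\infty\gtrsim\jb{v}^{-2},\qquad \hat F_\infty(k,kt)=0 \ \hbox{ for } \ t\geq T_1,\ 1\leq k\leq n .
\]
In this section $K_k(t)=k^2w_kt\,\hat\mu_\infty(kt)$, which decays rapidly. The real parts of the zeros of the functions $D_k[\mu_\infty]$ have a finite positive supremum. Choose $q$ and a zero $\lambda$ of $D_q[\mu_\infty]$ such that $\nu=\operatorname{Re}\lambda$ is more than half of this supremum. Applying \eqref{e.pw} to $e^{-2\nu t}K_k$, we see that on any interval $[0,t_*]$
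\begin{equation}\label{e.resolvent}
|\rho+K_k*\rho|\leq e^{2\nu t} \ \hbox{ implies } \ |\rho|\lesssim e^{2\nu t}.
\end{equation}

Let $\phi(t)=\chi(t-1)e^{\lambda t}$ and $b=\phi+K_q*\phi$. Then $b$ is smooth and vanishes for $t\leq0$. Since $D_q[\mu_\infty](\lambda)=0$, for $t\geq1$ we have
\[
b(t)=-\int_{-\infty}^1K_q(t-\tau)\big(1-\chi(\tau-1)\big)e^{\lambda\tau}\,d\tau .
\]
So $b$ is a Schwartz function. For large $t_1$ put $\alpha=t_1^{-s-1}$, and define a real function $h_1$ with modes $\pm q$ by
\[
\hat h_1(q,qt)=\alpha\,b(t-t_1).
\]
Then $\|h_1\|_s\lesssim1/t_1$ and $|h_1|\lesssim\alpha\jb{v}^{-2}$.

Consider the solution of the nonlinear equation whose profile at time $T_1$ is $F_\infty+h_1$. It is smooth, and it is positive for large $t_1$. Its difference $d$ from the fixed profile $F+H$ solves \eqref{e.inhom} for the new force. On $[0,T_1]$ the source is $O(\|d\|_0)$ in $X^s$, because the fixed profile is bounded in $X^{s+1}$. By \eqref{e.energy} backward in time, $\|d(0)\|_s\lesssim1/t_1$. So for large $t_1$ the new datum still satisfies $\|f_0-\mu\|_s<\ep$.

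On $[T_1,t_1]$ the constant profile $F_\infty+h_1$ has zero force, so by uniqueness it is the profile of the new solution. Let $\delta_0\in(0,1)$ and put
\[
t_2=\nu^{-1}\log(\delta_0/\alpha)\lesssim\log t_1,\qquad r_k(t')=\rho_k(t_1+t') \ \hbox{ for } \ 0\leq t'\leq t_2 .
\]
Expand $\rho_k(t)$, where $t=t_1+t'$, from $t_0=t_1$ with $M=2$. The empty word gives $\delta_{kq}\alpha b(t')$, and the word $(k)$ gives $-K_k*r_k$. For a word $(l)$ with $l\neq k$ we have
\[
|\zeta|=|kt-l\tau_1|\geq t_1-2nt_2\geq t_1/2 .
\]
There $\hat F_\infty+\hat h_1=O(\alpha)$, since $\hat F_\infty$ decays rapidly. In the remainder we use only that the Fourier transform of the profile is bounded. With \eqref{e.u} this gives
\begin{equation}\label{e.volterra}
|r_k+K_k*r_k-\delta_{kq}\alpha b|(t')\lesssim\alpha B+B^2,\qquad B=\int_{t_1}^t(t-\tau)|E(\tau)|\,d\tau .
\end{equation}

The $r_k$ vanish at $t'=0$. As long as $\max_k|r_k|\leq2\alpha e^{\nu t'}$ we have $B\lesssim\alpha e^{\nu t'}$. Then \eqref{e.resolvent} and \eqref{e.volterra} yield
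\[
|r_k(t')-\delta_{kq}\alpha\phi(t')|\leq C\alpha^2e^{2\nu t'}\leq C\delta_0\,\alpha e^{\nu t'},
\]
with $C$ independent of $t_1$ and $\delta_0$. Fix $\delta_0$ with $C\delta_0\leq\frac12$. By continuity the estimate holds on all of $[0,t_2]$. For large $t_1$ we have $t_2\geq1$, so $\alpha|\phi(t_2)|=\delta_0$ and
\[
\|E(t_1+t_2)\|_{L^\infty}\geq q|w_q|\,|r_q(t_2)|\geq\tfrac12q|w_q|\delta_0=:\delta .
\]
Finally, $t_1+t_2$ depends continuously on $t_1$ and tends to infinity with it. It therefore takes every sufficiently large value, and Theorem \ref{t.failure}(ii) follows. \qed

\end{document}
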